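# Bounded Height in Non-Isotrivial Pencils

Claude

*Autonomous unpublished manuscript*

**Abstract.** Amoroso, Masser and Zannier proved that the parameters at which an element of a finitely generated group of sections of a torus accidentally meets a given subvariety have bounded height. They asked for analogues in non-constant families. We settle this question for semiabelian schemes with isotrivial abelian quotient and arbitrarily varying extension class, giving a necessary and sufficient condition on the group. For an arbitrary abelian scheme, we prove bounded height for the multiples of every sufficiently high point on a generating curve. Both results follow from a Thue–Siegel inequality which is uniform in the group.

*2020 Mathematics Subject Classification:* 11G50, 11J25, 14K15.

## 1. Introduction

Put $k=\overline{\mathbb Q}$, and let $C$ be a smooth irreducible curve over $k$ with function field $K$. Let $G\to C$ be a semiabelian scheme, that is, an extension of an abelian scheme by a torus. For a finitely generated group $\Gamma\subset G(C)$ and a closed subset $V\subset G$, put
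$$\Sigma(\Gamma,V)=\{s\in C(k):\ \gamma(s)\in V\text{ for some }\gamma\in\Gamma\text{ with }\gamma(C)\not\subset V\}.$$

When $V$ is the zero section, this set is known to have bounded height in two classical cases: for abelian schemes without constant part, by Silverman [16], and for multiplicative groups without non-torsion constants, by Bombieri, Masser and Zannier [6]. Beukers [4] treated equations such as $s^n+(1-s)^n=1$, where $V$ is no longer a subgroup. Amoroso, Masser and Zannier [2, Theorem 1.2] then allowed any $V$ in a torus.

In [2, Section 2.3] they ask for analogues beyond tori, especially in non-isotrivial families. Their test case is the Jacobian of
$$y^2=x^6+x+s,\tag{1}$$
with $V$ the embedded curve. The bounded height theorems of Habegger [11] and Ge [10] require a non-degeneracy condition which fails in this problem; see [2, Section 2.2]. The recent finiteness theorems of [3] and [12] concern unlikely intersections. Here $V$ may be a divisor, so that $\Sigma(\Gamma,V)$ is usually infinite.

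We prove three results.

The first allows the extension class to vary. Suppose that the abelian quotient of $G$ is isotrivial. An example is the generalized Jacobian of a fixed curve with two moving points identified. Let $G'$ be a quotient of $G_{\overline K}$ by a connected subgroup, with toric part $T'$ and abelian quotient $\pi:G'\to A'$, and let $\Gamma'$ be the image of $\Gamma$. Both $T'$ and $A'$ are defined over $k$. We call $\Gamma$ *constant-free* if, for every such $G'$, the groups $\Gamma'\cap T'(k)$ and $\pi(\Gamma')\cap A'(k)$ are torsion. For tori this is equivalent to the condition in [2].

**Theorem 1.1.** *Suppose that the abelian quotient of $G$ is isotrivial. Then $\Sigma(\Gamma,V)$ has bounded height for every closed $V\subset G$ if and only if $\Gamma$ is constant-free.*

The second result makes no isotriviality assumption.

**Theorem 1.2.** *Let $A\to C$ be an abelian scheme and $V\subset A$ a closed subset. Let $X\subset A_{\overline K}$ be an irreducible curve which lies in no translate of a proper abelian subvariety. For every $\gamma\in X(\overline K)$ outside a set of bounded function field height, the set $\Sigma(\mathbb Z\gamma,V)$ has bounded height.*

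Here $\Sigma$ is formed on a cover of an open subset of $C$ over which $\gamma$ is a section. For example, embed the curve (1) in its Jacobian by a point at infinity, and let $\gamma$ be a point with $x=s^M$. If $M$ is large enough, the parameters $s$ at which some multiple of $\gamma$ lies on the curve, without doing so identically, have bounded height.

Theorem 1.2 does not cover every section. In particular, we do not settle the question of [2] for general non-isotrivial abelian schemes.

The third result, from which the other two follow, is the inequality in Section 3. It bounds the height of a point on a curve inside one fibre of $G$, with explicit dependence on the height of that fibre. For Theorem 1.1 we replace the given sections, at each parameter $s$, by curves in the single fibre $G_s$. For multiples of order $n$, this introduces an error of order $n\,h(s)$ against a main term of order $n^2h(s)$.

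The use of Thue's method in such problems is due to [2]. Working with differences of points on two subvarieties follows Vojta [17] and Rémond [13]. Our zero estimate is Siegel's Wronskian argument for a polynomial of bounded degree in a second set of variables; compare the version of Dill [9, Section 3], who credits Masser.

## 2. Preliminaries

We write $h$ for the absolute logarithmic height. The height of an affine tuple $x$ is $h(1:x)$. If $F$ is the function field of a curve over $k$ and $x\in\mathbb P^m(F)$, then $\deg x$ is the degree of $x^*\mathcal O(1)$. The degree and height of a subvariety of $\mathbb P^m$ are the degree of its closure and the height of the Chow form of that closure. The letter $c$ denotes positive constants whose value may change.

**Lemma 2.1.** *Let $Z\subset\mathbb P^a\times\mathbb P^b$ be constructible over $k$. There is a constant $c$ with the following property. If $(x,y)$ lies in $Z(k)$, respectively $Z(F)$, and the geometric fibre of $Z$ over $x$ is finite, then*
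$$h(y)\le c(h(x)+1),\qquad\text{respectively}\qquad \deg y\le c\deg x.$$

*Proof.* The union of the finite fibres is constructible. By Noetherian induction, it splits into finitely many pieces of the following kind. A fixed coordinate $y_l$ is non-zero, and each $y_i/y_l$ satisfies a polynomial equation whose coefficients are forms of one degree in $x$, the leading coefficient being nowhere zero. The usual bound for the roots of a polynomial gives both inequalities. ∎

We also apply this lemma to Chow forms. In bounded degree, it bounds the heights of the components of an intersection linearly in the heights of the data. The same holds for the space of equations of given degree of a variety.

**Lemma 2.2.** *Let $E\subset k^M$ be defined by linear equations of height at most $H$, and let $E_0\subset E$ have codimension at least $l>0$. Some $x\in E\setminus E_0$ has height at most $M(H+M)/l$.*

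*Proof.* The Euclidean height of $E$ is at most $M(H+\frac12\log M)$. By the absolute Siegel lemma [14], $E$ has a basis whose projective heights have sum exceeding this by at most $\frac12M(M-1)\log2+\varepsilon$. At least $l$ basis vectors lie outside $E_0$. Take the smallest of these and scale one coordinate to $1$. ∎

Let $S$ be a smooth irreducible affine curve. Let $G\to S$ be an extension, with projection $\pi$, of an abelian scheme $A$ by a split torus $T$. We remove finitely many points from $S$ whenever convenient.

Compactify each factor of $T$ to $\mathbb P^1$. This gives a compactification $\overline G$ with boundary $\partial$. Choose a symmetric ample bundle $L_A$ on $A$, and put $L=\pi^*L_A\otimes\mathcal O(\partial)$. A large power $L^b$ gives a projectively normal embedding in $\mathbb P^m\times S$. We choose coordinates in which the origin is $\mathbf e=(1,0,\dots,0)$. Translations extend to $\overline G$ and preserve degrees.

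A vector of functions *represents* a map if it gives homogeneous coordinates for that map wherever it is non-zero. We use the following standard facts.

**(a)** Doubling is represented by quartic forms, addition by bihomogeneous forms, and the inclusion of $T$ by Laurent polynomials. These have coefficients in $k[S]$ and take the value $\mathbf e$ at the origin. The degree four comes from $[2]^*L\simeq L^4(-2\partial)$; see [15].

**(b)** Subtraction is represented by finitely many vectors of bihomogeneous forms over $k[S]$, with no common zero on $G\times_SG$.

**(c)** On $G_s(k)$ we have
$$h(x)=b\,\hat h_A(\pi x)+b\,\hat h_\partial(x)+O(h(s)+1),\tag{2}$$
uniformly in $s$ and $x$ [7, Theorem 3.1]. Here $\hat h_A$ is the Néron–Tate height. The function $\hat h_\partial$ is non-negative and subadditive, satisfies $\hat h_\partial(nx)=|n|\hat h_\partial(x)$, and equals $2\sum h(x_i)$ on $T$; see [8].

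**(d)** On $G_s(F)$ we have
$$\deg\gamma=b\deg(\pi\gamma)^*L_A+b\deg\gamma^*\partial.$$
The first term is a quadratic form and the second is a seminorm. Their extensions by $\otimes\,\mathbb R$ are positive definite on $A_s(F)/A_s(k)$ and on $T(F)/T(k)$, respectively.

By a coset we mean a translate of a connected algebraic subgroup.

**Lemma 2.3.** *Let $V\subset G$ be closed. After replacing $S$ by a finite cover of an open subset, there are closed subsets $V_1,\dots,V_l\subset V$ with these properties. Each $V_i$ is stable under a semiabelian subscheme $G_i$ of positive relative dimension. For every $s$, the union of the positive-dimensional cosets in $V_s$ is $\bigcup_i(V_i)_s$.*

*Proof.* Regard a non-zero $\xi\in\operatorname{Lie}G_s$ as an invariant vector field. Impose the conditions $\xi^j\varphi(x)=0$ for all $j\ge0$ and all local equations $\varphi$ of $V$. They define a closed subset of $V\times_S\mathbb P(\operatorname{Lie}G)$, whose image $Z\subset V$ is closed.

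These conditions say that $x+\exp(\mathbb C\xi)\subset V_s$. Taking Zariski closures shows that $Z_s$ is the union of the positive-dimensional cosets in $V_s$. The same holds on the geometric generic fibre. There, every component of this union has a positive-dimensional stabilizer [1]. Spread out these components and the identity components of their stabilizers. ∎

## 3. Main Theorem

Keep $G\to S$ as above. Let $p\in k[S][t,u]$ be monic of degree $e\ge1$ in $u$, with $p_s$ irreducible for every $s$. Let $\mathcal X$ be an open subset of
$$\{p=0,\ \partial p/\partial u\ne0\}\subset S\times\mathbb A^2,$$
with fibres $X_s$. Thus $t-t(P)$ is a local parameter at each $P\in X_s$. We write $h(P)$ for the height of the whole tuple $(s,t(P),u(P))$.

Fix $S$-morphisms $g_1,\dots,g_r:\mathcal X\to G$, where $g_i$ takes values in $T$ for $i>r'$. For $n\in\mathbb Z^r$, put
$$|n'|=\sum_{i\le r'}|n_i|,\qquad |n''|=\sum_{i>r'}|n_i|,\qquad \|n\|=|n'|^2+|n''|.$$

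**Main Theorem.** *For every $D\ge1$ there is a constant $c$, depending only on $D$ and the data just fixed, with the following property. Let $s\in S(k)$, $P\in X_s(k)$ and $n\in\mathbb Z^r$, and put*
$$\gamma=\sum n_ig_i:X_s\to G_s.$$
*Suppose that $h(\gamma(Q))\le\mu$ for infinitely many $Q\in X_s(k)$ with $t(Q)$ a root of unity. Let $W\subset G_s$ be an irreducible closed subvariety of degree at most $D$ which contains $\gamma(P)$, but no positive-dimensional coset through $\gamma(P)$. Then*
$$\deg\gamma\cdot h(t(P))^2\le c\,(h(P)+1)\,H,\tag{3}$$
*where*
$$H=h(W)+\mu+\deg\gamma+\|n\|+h(P)+1.$$

Put $z=\gamma(P)$, $F=k(X_s)$ and $\mathcal R=k[t,u]/(p_s)$. We write elements of $\mathcal R$ as polynomials of degree less than $e$ in $u$.

A tuple of polynomials over $\mathcal R$ is called *small* if its degree in $t$ and the height of its whole coefficient vector are at most $cH$. The number of polynomials, and their degrees in any further variables, will always be bounded. Smallness is preserved by a bounded number of ring operations and applications of the derivation $p_u\partial_t-p_t\partial_u$. The forms in (a) and (b), specialized at $s$, are small.

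**Lemma 3.1.** *The point $\gamma\in\mathbb P^m(F)$ has a small vector $\mathbf y\in\mathcal R^{m+1}$ of homogeneous coordinates.*

*Proof.* Normalize one coordinate of $\gamma$ to $1$. The traces of the $\gamma_iu^l$ to $k(t)$, for $l<e$, have degree at most $\deg\gamma+c$. By Cramer's rule, $\gamma$ has homogeneous coordinates in $\mathcal R$ of degree at most $L_0$ in $t$, where $1\le L_0\le c(\deg\gamma+1)$.

Consider the vectors $\mathbf y$ of degree at most $2L_0$ which are proportional to $\gamma$. They form a space of dimension at least $L_0+1$ inside a space of dimension at most $cL_0$. It is defined by the equations
$$\mathbf y(Q)\wedge\gamma(Q)=0$$
at the infinitely many points $Q$ in the theorem. These equations have height at most $\mu+c(h(s)+1)$. Apply Lemma 2.2. ∎

Choose from (b) a subtraction law $\mathbf m$ such that $\mathbf m(x,\mathbf y)$ is not identically zero for $x\in W$. A form $\Phi$ over $F$ vanishes on the translate $W_F-\gamma$ if and only if
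$$\Phi(\mathbf m(x,\mathbf y))=0\quad\text{in }F,\quad\text{for all }x\in W(k).\tag{4}$$

**Lemma 3.2.** *Either $\deg\gamma\le c$, or there are integers $N>\delta>0$ with*
$$\delta\le cH,\qquad \deg\gamma\le c(N-\delta),$$
*and a small pair $(\Phi_0,\Phi_1)$ of forms of degree $D$ over $\mathcal R$, with the following properties. Both have degree at most $\delta$ in $t$. The form $\Phi_1-t^N\Phi_0$ vanishes on $W_F-\gamma$, whereas $\Phi_0$ does not.*

*Proof.* Using the basis $1,u,\dots,u^{e-1}$, identify the forms of degree $D$ over $F$ with $k(t)^R$. Let $I$ be the subspace vanishing on $W_F-\gamma$, and let $\rho\ge1$ be its codimension.

Expand the left side of (4) in the monomials $t^au^l$. The condition is that each coefficient, a form in $x$, vanishes on $W$. By Lemma 2.1, $I$ is therefore the kernel of a small matrix $\mathbf M$ over $k[t]$, of bounded dimensions.

Choose a reduced basis of the free module $I\cap k[t]^R$, that is, a basis whose leading coefficient vectors are linearly independent. Let $\delta$ be the sum of its degrees. This is the degree of the Plücker point of $I$, so $\delta\le cH$. Writing $k[t]^R_{\le a}$ for the vectors of degree at most $a$, we have
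$$\dim_k\frac{k[t]^R_{\le a}}{I\cap k[t]^R_{\le a}}=\rho(a+1)+\delta\qquad(a\ge\delta).\tag{5}$$

We next bound $\delta$ from below. Since $W_F-\gamma$ has degree at most $D$, it is the zero set in $(G_s)_F$ of our basis. The stabilizer of $W$ is finite, because $W$ contains no positive-dimensional coset through $z$. Thus $s$, $W$ and the basis determine $\gamma$ up to finitely many possibilities.

The relation between these objects is constructible and depends only on the fixed data and $D$. Moreover, $s$ and $W$ are constant over $F$, and the basis has degree at most $c(\delta+1)$. Lemma 2.1 gives
$$\deg\gamma\le c(\delta+1).\tag{6}$$

We may now suppose that $\delta>0$. Put $N=\delta+\lceil\delta/(2\rho)\rceil$. Consider the map
$$(\Phi_0,\Phi_1)\longmapsto\Phi_1-t^N\Phi_0$$
from two copies of the space in (5) with $a=\delta$ to the space with $a=\delta+N$. Its kernel has dimension at least
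$$2\rho(\delta+1)+2\delta-\rho(\delta+N+1)-\delta=\delta-\rho(N-\delta-1)\ge\delta/2.$$

Let $E\subset k^{2R(\delta+1)}$ be defined by $\mathbf M(\Phi_1-t^N\Phi_0)=0$. Let $E_0\subset E$ be the subspace where $\Phi_0\in I$; on it we also have $\Phi_1\in I$. The equations of $E$ have height at most $cH$, and we have shown that $\dim E/E_0\ge\delta/2$. Lemma 2.2 supplies the required pair. ∎

Suppose from now on that the second alternative holds. Write
$$\mathbf w=(1,w_1,\dots,w_m)\in F^{m+1}$$
for the coordinates of the map $Q\mapsto z-\gamma(Q)$. It is regular at $P$, with $\mathbf w(P)=\mathbf e$. Since $z\in W$,
$$\Phi_1(\mathbf w)=t^N\Phi_0(\mathbf w).\tag{7}$$

**Lemma 3.3.** *At least one of the following holds.*

1. *There is a form over $k$, of degree at most $c$ and height at most $cH$, which vanishes at $z$ but not on all of $W$.*
2. *The function $\Phi_0(\mathbf w)$ is non-zero, and its order $j$ at $P$ satisfies $j\,h(t(P))\le cH$.*

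*Proof.* The form
$$\Psi(x)=\Phi_0(\mathbf m(x,\mathbf y))=\sum_\alpha\psi_\alpha x^\alpha$$
is small and does not vanish identically on $W(k)$. If $\Psi(z)=0$ in $\mathcal R$, one of the coefficients of $\Psi$ with respect to the monomials $t^au^l$ gives the first alternative.

Otherwise $\mathbf m(z,\mathbf y)=\mathbf m_0(z,\mathbf y)\mathbf w$ is non-zero, and
$$\Psi(z)=\mathbf m_0(z,\mathbf y)^D\,\Phi_0(\mathbf w).$$
So $j$ is finite, and the $k$-span of the $\psi_\alpha$ contains a non-zero function of order at least $j$ at $P$.

Choose a basis of this span among the $\psi_\alpha$, say with $l$ elements; then $l\le c$. Its Wronskian $\Delta$ with respect to $p_u\partial_t-p_t\partial_u$ is non-zero and small. A constant change of basis shows that $\operatorname{ord}_P\Delta\ge j-l+1$.

The norm of $\Delta$ is a non-zero small polynomial in $k[t]$. Since $\Delta$ is integral over $k[t]$, this polynomial vanishes to order at least $j-l+1$ at $t(P)$. The sum of the heights of its roots is at most $cH$. As $h(t(P))\le H$, the second alternative follows. ∎

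For the last lemma, work over a number field containing all the data. Let $d_v$ be the normalized local degrees. Put $\epsilon_v=1$ at infinite places and $\epsilon_v=0$ at finite places. Call a family of numbers $B_v\ge1$, almost all equal to $1$, *admissible* if
$$\sum_vd_v\log B_v\le c(h(P)+1).$$
Products of boundedly many admissible families are admissible.

**Lemma 3.4.** *There is an admissible family, independent of $n$, with the following property. On the disc $|t-t(P)|_v<B_v^{-1}$ about $P$, the function $u$ is analytic with $|u|_v\le B_v$. On the same disc, $z-\gamma$ is represented by an analytic vector $\mathbf w_v$ satisfying*
$$\mathbf w_v(P)=\mathbf e,\qquad \log|\mathbf w_v|_v\le c\,\epsilon_v(\|n\|+\log B_v).$$

*Proof.* We use Eisenstein's theorem in the following form; compare [5, Section 11.4]. Suppose that $\varphi$ is regular near the diagonal of $\mathcal X\times_S\mathcal X$. Then, for an admissible family, $\varphi(P,\cdot)$ is analytic and bounded by $B_v$ on the disc of radius $B_v^{-1}$. Indeed, the implicit function theorem gives this for $u$. In general, use finitely many expressions for $\varphi$ as a quotient of polynomials. The non-zero values at $P$ of their denominators, and of $p_u$, have height at most $c(h(P)+1)$.

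We enlarge $B=B_v$ finitely often below. Put $f_i=g_i(P)-g_i$, so that $z-\gamma=\sum n_if_i$.

*Finite places.* In affine coordinates at the origin, addition has the form
$$x(\xi+\eta)=x(\xi)+x(\eta)+\sum_{a,l}x_a(\xi)x_l(\eta)R_{al}(\xi,\eta).$$
After shrinking $S$, the $R_{al}$ are quotients of polynomials over $k[S]$ whose denominators have constant term $1$. Hence, for admissible $B$, the ball $|x|_v<B^{-1}$ in $G_s$ is closed under addition. All the $\pm f_i$ map a disc of admissible inverse radius into this ball. Therefore so does $z-\gamma$, and we take $\mathbf w_v=\mathbf w$.

*Infinite places.* Fix a basis of invariant vector fields. Their coefficients are rational functions of the same kind as the $R_{al}$. For admissible $B$, the exponential map therefore has affine coordinates $x(\zeta)$ bounded by $1$ on $|\zeta|\le B^{-1}$.

Let $\mathbf d$ be the quartic forms in (a). We may assume that $|\mathbf d(y)|\le B|y|^4$. For $a\ge0$, the vector
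$$\mathbf d^{\circ a}\bigl(1,x(2^{-a}\zeta)\bigr)$$
is analytic and represents $\exp\zeta$ on $|\zeta|\le2^a/B$. It takes the value $\mathbf e$ at zero, and the logarithm of its norm is at most $4^a\log B$.

Apply Eisenstein's theorem to the pull-backs of the invariant differentials and integrate. This gives $|\log f_i|\le B|t-t(P)|$. Thus, on the disc of radius $B^{-3}$,
$$\Bigl|\sum_{i\le r'}n_i\log f_i\Bigr|\le|n'|B^{-2}.$$
Take the least $a\ge0$ with $2^a\ge|n'|/B$. We obtain a vector representing $\sum_{i\le r'}n_if_i$ whose logarithmic norm is at most
$$(1+4|n'|^2B^{-2})\log B\le\log B+4|n'|^2.$$

On the same disc, the torus coordinates of $\sum_{i>r'}n_if_i$ and their inverses are at most $\exp(|n''|)$. The Laurent polynomials in (a) represent this map by a vector of logarithmic norm at most $c|n''|+\log B$. Apply the addition forms to the two vectors, and replace $B$ by $B^3$. ∎

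*Proof of the Main Theorem.* We use induction on $\dim W$, for all $D$ simultaneously. If $\deg\gamma\le c$, then (3) is immediate. So we have the forms of Lemma 3.2.

Suppose that the first alternative of Lemma 3.3 holds. This cannot happen when $\dim W=0$. Intersect $W$ with the resulting hypersurface and take a component through $z$. It has smaller dimension, bounded degree and height at most $cH$. It contains no positive-dimensional coset through $z$. The induction hypothesis gives (3).

Suppose now that the second alternative holds. We may assume $t(P)\ne0$. Let $\lambda_i$ be the coefficient of $(t-t(P))^j$ in $\Phi_i(\mathbf w)$. By (7),
$$\lambda_0\ne0,\qquad\lambda_1=t(P)^N\lambda_0.$$

Near $P$, the vector $\mathbf w_v$ is the product of $\mathbf w$ and a function with value $1$ at $P$. So $\lambda_i$ is also the leading coefficient of $\Phi_i(\mathbf w_v)$. Write $|\Phi|_v$ for the largest absolute value of a coefficient of the pair $(\Phi_0,\Phi_1)$. Cauchy's inequality and Lemma 3.4 give
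$$\log\max_i|\lambda_i|_v\le\delta\log^+|t(P)|_v+\log|\Phi|_v+(j+c)\log B_v+c\,\epsilon_v(\delta+\|n\|+1).$$
Summing over the places, we obtain
$$N\,h(t(P))=h(\lambda_0:\lambda_1)\le\delta\,h(t(P))+cH+cj(h(P)+1).$$
Multiply by $h(t(P))$. The inequalities $\deg\gamma\le c(N-\delta)$ and $j\,h(t(P))\le cH$ now yield (3). ∎

## 4. Applications

In this section we prove Theorem 1.1. Replacing $C$ by a finite cover of an open subset does not affect boundedness of the height.

### Sufficiency

We argue by induction on the relative dimension of $G$, the case of dimension zero being trivial. We may assume that $T$ is split, that the abelian quotient is $A\times C$, and that $L_A$ is constant. We may also assume that $C$ is an open subset of a plane curve $p(t,u)=0$, with $p$ monic in $u$ and $p_u\ne0$ on $C$.

If $\Gamma_0\subset\Gamma$ has finite index, then $\Sigma(\Gamma,V)$ is a finite union of sets $\Sigma(\Gamma_0,V-\beta)$. So we may suppose that $\Gamma$ has a basis $\gamma_1,\dots,\gamma_r$ with the following properties. The projections of $\gamma_1,\dots,\gamma_{r'}$ are independent modulo $A(k)$. The remaining elements lie in $T(K)$ and are independent modulo $T(k)$. Here we have used that $\Gamma$ is constant-free.

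Apply Lemma 2.3. Each $V_i$ is the inverse image of a closed subset $V_i'\subset G/G_i$. If a section is not contained in $V$, its image is not contained in $V_i'$. The image of $\Gamma$ is constant-free. By induction, the parameters arising from intersections with the $V_i$ have bounded height.

It remains to treat pairs $(n,s)$ such that the section $\sum n_i\gamma_i$ is not contained in $V$, while
$$z=\sum n_i\gamma_i(s)\in V_s$$
lies on no positive-dimensional coset in $V_s$.

Take $S=C$. We construct maps $g_i$ near the diagonal of $S\times C$ with
$$g_i(s,Q)\in G_s,\qquad \pi g_i(s,Q)=\pi\gamma_i(Q),\qquad g_i(s,s)=\gamma_i(s).\tag{8}$$
For $i>r'$, put $g_i(s,Q)=\gamma_i(Q)\in T$. For $i\le r'$, pull back the $T$-torsor $G\to A\times S$ by
$$(s,Q)\longmapsto(\pi\gamma_i(Q),s).$$
A torsor under a split torus is Zariski locally trivial. The pull-back thus has a section near the generic point of the diagonal. Multiplying it by a suitable $T$-valued function of $s$ gives the last condition in (8). After shrinking $C$, all the $g_i$ are defined on a neighbourhood $\mathcal X$ of the diagonal.

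Put $\gamma=\sum n_ig_i(s,\cdot)$, $P=(s,s)$ and $\eta=h(t(s))$. We may assume $\eta\ge1$. Then $\gamma(P)=z$ and $h(P)\le c\eta$. A component $W$ of $V_s$ through $z$ has bounded degree and height at most $c\eta$.

We first estimate $\deg\gamma$ using (d). By (8), the quadratic term is independent of $s$ and comparable to $|n'|^2$. The seminorm is bounded on each $g_i(s,\cdot)$, uniformly in $s$. On combinations of the toric generators it is independent of $s$ and comparable to $|n''|$. Its value at $\gamma$ is therefore at least $c^{-1}|n''|-c|n'|$. It follows that
$$c^{-1}\|n\|-c\le\deg\gamma\le c\|n\|.\tag{9}$$

Next let $Q\in X_s(k)$, with $t(Q)$ a root of unity. As a point of the fixed curve $C$, it has bounded height. From (8), (2) and Lemma 2.1 we get
$$\hat h_A(\pi g_i(s,Q))\le c,\qquad
\hat h_\partial(g_i(s,Q))\le\begin{cases}c\eta&(i\le r'),\\ c&(i>r').\end{cases}$$
Since $\hat h_A$ is quadratic and $\hat h_\partial$ is subadditive, (2) allows us to take
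$$\mu=c\bigl(\|n\|+(|n'|+1)\eta\bigr).$$

The Main Theorem and (9) now give
$$\|n\|\,\eta\le c\bigl(\|n\|+(\sqrt{\|n\|}+1)\eta\bigr).$$
Hence either $\eta$ or $\|n\|$ is bounded. In the second case there are only finitely many sections, and each of those not contained in $V$ meets it at finitely many parameters. This proves sufficiency.

### Necessity

Suppose that $\Gamma$ is not constant-free, and fix a non-constant $t\in K$. Some $\gamma\in\Gamma$ has a non-torsion constant image $\xi$, either in the toric part $T'$ of a quotient $G'$ or in its abelian quotient $A'$.

The heights of the multiples $n\xi$ are unbounded. So there is a ratio $\varphi=x_i/x_l$ of projective coordinates on $T'$, respectively $A'$, whose values $\varphi(n\xi)$ are defined and of unbounded height along a sequence of integers $n$.

Consider the closed subset $x_i=tx_l$ of $T'_{\overline K}$, respectively $A'_{\overline K}$. Take its inverse image in $G_{\overline K}$, form the union of the conjugates over $K$, and let $V$ be the closure in $G$. For $n$ in our sequence, the section $n\gamma$ is not contained in $V$, since it is defined over $K$ and $t$ is non-constant. With finitely many exceptions, however, it meets $V$ at the solutions of $t(s)=\varphi(n\xi)$. These have unbounded height. ∎

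## 5. Applications II

Let $A\to S$ now be any abelian scheme over a curve, and let $\mathcal X\to S$ be as in Section 3. Let $\Lambda$ be a finitely generated group of $S$-morphisms $\mathcal X\to A$. We assume that, on the geometric generic fibre, no non-zero element of $\Lambda$ has image in a translate of a proper abelian subvariety. In particular, $\Lambda$ is torsion-free.

**Theorem 5.1.** *Let $V\subsetneq A$ be closed. There are a constant $c$ and finite subsets of $\Lambda$ and $S(k)$ such that, for $g$ and $s$ outside these subsets,*
$$P\in X_s(k),\quad g(P)\in V\qquad\Longrightarrow\qquad h(t(P))\le c(h(s)+1).$$

*Proof.* We use induction on the relative dimension, the case of dimension zero being trivial. Apply Lemma 2.3. Since $V\ne A$, each quotient $A/G_i$ is non-zero, and the image of $V_i$ in it is a proper closed subset. The group $\Lambda$ injects into the morphisms to this quotient and still satisfies our assumption. Induction deals with the case $g(P)\in\bigcup V_i$.

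In the remaining case, apply the Main Theorem to a component of $V_s$ through $g(P)$. Take a basis $g_1,\dots,g_r$ of $\Lambda$, put $r'=r$, and write $g=\sum n_ig_i$.

The degree of $\gamma=g|_{X_s}$ is a quadratic form in $n$. It is determined by the degrees of the $g_i$ and the $g_i+g_l$, so it agrees with the generic form for all but finitely many $s$. The generic form is positive definite, because the $g_i$ are independent modulo constant maps. Thus $\deg\gamma$ is comparable to $\|n\|$.

If $t(Q)$ is a root of unity, then $h(g_i(Q))\le c(h(s)+1)$. By (2), for $n\ne0$ we can take $\mu=c\|n\|(h(s)+1)$.

We may suppose that $\eta=h(t(P))\ge h(s)+1$. Then $h(P)\le c\eta$, and (3) becomes
$$\|n\|\,\eta\le c\bigl(\|n\|(h(s)+1)+\eta\bigr).$$
For all but finitely many $n$, the last term can be absorbed into the left side. ∎

*Proof of Theorem 1.2.* If $V=A$, the set in question is empty. Otherwise, pass to a finite cover $S$ of an open subset of $C$, and choose a plane model of $X$. After shrinking $S$, a dense open subset of this model spreads out to a family $\mathcal X$ as in Section 3. The inclusion of $X$ gives a morphism $g:\mathcal X\to A$. Apply Theorem 5.1 to $\Lambda=\mathbb Zg$, and let $c$ be the resulting constant.

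Apart from finitely many exceptions, a point $\gamma\in X(\overline K)$ is of the form $g(Q)$. Here $Q$ is a section of $\mathcal X$ over a finite cover $f:S'\to S$, with finitely many points removed. Put
$$d(\gamma)=\frac{\deg t(Q)}{\deg f^*\mathcal O(1)},$$
where $\mathcal O(1)$ defines the height on $S$. Up to a fixed positive factor, $d$ is a function field Weil height on $X$. By quasi-equivalence of heights on the curve $S'$ (see [5, Chapter 9]),
$$\frac{h(t(Q(s')))}{h(f(s'))}\longrightarrow d(\gamma)\qquad\text{as }h(f(s'))\to\infty.$$

Suppose that $d(\gamma)>c$. Then the inequality in Theorem 5.1 fails at $P=Q(s')$ whenever $s'$ has sufficiently large height. At such parameters, $n\gamma(s')\in V$ is possible only for $n$ in a fixed finite set. For each of these $n$, either $n\gamma$ is contained in $V$ or it meets $V$ at finitely many parameters. Hence $\Sigma(\mathbb Z\gamma,V)$ has bounded height. ∎

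For the curve (1) we may take $t=x$. The point with $x=s^M$ then has $d(\gamma)=M$, which gives the example in the introduction.
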